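\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,{\mathrm d}}
\newcommand{\p}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ly}{\langle y\rangle}
\allowdisplaybreaks

\begin{document}

\title[Collapse on a circle for the Zakharov system]
{Solutions with finite time collapse on a circle for the three dimensional Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Zakharov system, which models Langmuir waves in a plasma.
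Its solutions in three dimensions have been expected to collapse in finite time since the work of Zakharov in 1972, while the virial argument of Merle yields blow-up only in finite or infinite time.
We construct smooth solutions of finite energy in $\R^3$ which blow up in finite time.
Their whole mass concentrates on a circle of prescribed radius, and their gradient grows like $(T-t)^{-1}$.
The same result holds for the full vectorial system, and for the scalar system in every dimension $d\geq4$, with a sphere of codimension two in place of the circle.
The proof places the planar profile of Glangetas and Merle along the circle and corrects it to all orders, the frequency being selected by a mass constraint.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{Section1}

\subsection{The problem of Langmuir collapse}\

Consider the scalar Zakharov system
\begin{equation}\label{Z}
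iu_t+\Delta u=nu,\qquad n_{tt}-\Delta n=\Delta|u|^2,\qquad x\in\R^d .
\end{equation}
The complex function $u$ is the envelope of the electric field, and the real function $n$ is the fluctuation of the ion density. The speed of sound has been scaled to $1$.
The mass $\int|u|^2$ and the energy
\[
\int_{\R^d}\Big[|\nabla u|^2+n|u|^2+\frac12n^2+\frac12\big||\nabla|^{-1}n_t\big|^2\Big]\dd x
\]
are conserved. System \eqref{Z} is a simplification of the vectorial model in $\R^3$,
\begin{equation}\label{VZ}
iE_t+\nabla(\dv E)-\alpha\,\nabla\times(\nabla\times E)=nE,\qquad n_{tt}-\Delta n=\Delta|E|^2,
\end{equation}
where $E$ takes values in $\mathbb C^3$ and $\alpha>0$.
We refer to \cite{SS} for the physical background and to \cite{BC, GTV, OT} for the local theory.

V. E. Zakharov \cite{Zak} predicted that Langmuir waves in three dimensions collapse in finite time. Formal and numerical studies support this prediction, see \cite{LPSSW, SS}. The rigorous results depend strongly on the dimension.

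For $d=2$, L. Glangetas and F. Merle \cite{GM1, GM2} found self-similar blow-up solutions.
N. Kishimoto and M. Maeda \cite{KM} transplanted them to the torus, and their asymptotic stability is the subject of the recent work of T.-E. Ghoul, J. Liu and N. Masmoudi \cite{GLM}.
For $d=4$, which is the energy critical dimension, J. Krieger and T. Schmid \cite{KS} constructed solutions which concentrate the ground state at a point in finite time.

For $d=3$, F. Merle \cite{Merle96} proved that radial solutions of negative energy become unbounded in finite \emph{or infinite} time. Z. Guo, K. Nakanishi and S. Wang \cite{GNW} obtained a dichotomy between scattering and growth below the ground state, with the same alternative.
To our knowledge, the following question has remained open.

\smallskip
\noindent$\clubsuit$
{\em Does the Zakharov system in $\R^3$ have a smooth solution of finite energy which blows up in finite time?}

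\subsection{Concentration on curves}\

Our approach is related to the theory of solutions concentrating on curves.
Building on the work of M. del Pino, M. Kowalczyk and J. Wei \cite{dPKW}, L. Duan, S. Wei and J. Yang \cite{DWY} constructed standing waves of a planar Gross-Pitaevskii equation which have unit mass and concentrate on closed curves.
They place a profile of lower dimension in the normal direction, expand the equation in Fermi coordinates and remove the errors by successive corrections. The frequency is left free, and is determined from the mass constraint.
They also show that the curvature of the curve has to be balanced by the trapping potential.

There are time-dependent analogues for the nonlinear Schr\"odinger equation.
P. Rapha\"el \cite{Rap} constructed solutions of the planar quintic equation which blow up on a circle.
J. Holmer and S. Roudenko \cite{HR} and I. Zwiers \cite{Zw} did so for the cubic equation in $\R^3$.
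These three works rest on the log-log regime. Collapsing rings were obtained in \cite{MRS} by a backward construction.


\section{Main results}\label{Section2}

\subsection{Existence of collapsing solutions}\

We first recall the planar profile.
\\[2mm]
{\bf Proposition A.} (\cite{GM1}, see also \cite{KM})
{\em For every small $a>0$ there are smooth radial real functions $P_a>0$ and $N_a$ on $\R^2$ such that
\[
\Delta P_a-P_a=N_aP_a,\qquad a^2(y\cdot\nabla+2)(y\cdot\nabla+3)N_a-\Delta N_a=\Delta P_a^2 .
\]
All derivatives of $P_a$ decay exponentially, and $|\nabla^kN_a(y)|\leq C_k\ly^{-3-k}$ for all $k\geq0$.}

\medskip
We fix such an $a$ and put $P(y)=a^{-1}P_a(y/a)$, $N(y)=a^{-2}N_a(y/a)$ and $\omega_0=a^{-2}$. Then
\begin{equation}\label{profile}
(-\Delta+\omega_0+N)P=0,\qquad (y\cdot\nabla+2)(y\cdot\nabla+3)N-\Delta N=\Delta P^2 .
\end{equation}

Let $d\geq3$ and $R>0$. For $x=(x',x_d)\in\R^{d-1}\times\R$ we set
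\[
r=|x'|,\qquad z=(z_1,z_2)=(r-R,\ x_d),\qquad \Sigma=\{x:\ z=0\}.
\]
Thus $\Sigma$ is a round sphere of dimension $d-2$, the components of $z$ are the normal Fermi coordinates, and $|z|=\operatorname{dist}(x,\Sigma)$. The measure of $\Sigma$ is denoted by $|\Sigma|$.

If $d=3$, we let $\varphi$ be the polar angle of $x'$ and let $\ell$ be any integer. If $d\geq4$, we take $\ell=0$.
A pair $(u,n)$ is called {\em symmetric} if $e^{-i\ell\varphi}u$ and $n$ depend on $x$ only through $z$. We write $H^\infty=\bigcap_mH^m(\R^d)$.

\begin{theorem}\label{thm}
Let $d\geq3$ and $R>0$. There exist $T>0$ and a symmetric solution $(u,n)\in C^\infty([0,T);H^\infty\times H^\infty)$ of \eqref{Z}, with $n_t(t)\in\dot H^{-1}$, which blows up at time $T$. With $\tau=T-t$, it has the following properties.

\smallskip
\noindent{\bf(1).} For some real function $\gamma(t)$,
\[
\Big\|u(t)-\frac{e^{i\gamma(t)+i\ell\varphi}}{\tau}P\Big(\frac z\tau\Big)\Big\|_{L^\infty}\leq C\tau^{-1/2},
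\qquad
\Big\|n(t)-\frac1{\tau^2}N\Big(\frac z\tau\Big)\Big\|_{L^\infty}\leq C\tau^{-3/2}.
\]

\noindent{\bf(2).} As $t\to T$, we have $\tau^2\|\nabla u(t)\|_{L^2}^2\to|\Sigma|\,\|\nabla P\|^2_{L^2(\R^2)}$, and $|u(t)|^2\dd x$ converges weakly to $\|P\|^2_{L^2(\R^2)}$ times the surface measure of $\Sigma$.

\smallskip
\noindent{\bf(3).} The solution extends smoothly to $[0,T]\times(\R^d\setminus\Sigma)$, and $u(T)=0$ on $\R^d\setminus\Sigma$.
\end{theorem}

The case $d=3$ answers the question of Section \ref{Section1}. The choice $\ell=1$ also gives collapse for the vectorial model.

\begin{corollary}\label{cor}
For every $\alpha>0$ and every circle in $\R^3$, system \eqref{VZ} has a solution in $C^\infty([0,T);H^\infty)$, with $T<\infty$ and $n_t(t)\in\dot H^{-1}$, which blows up at time $T$ exactly on that circle. Moreover, $\|\nabla E(t)\|_{L^2}$ is comparable to $(T-t)^{-1}$ as $t\to T$.
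\end{corollary}

\begin{remark}
The mass of the solution in Theorem \ref{thm} equals $|\Sigma|\,\|P\|^2_{L^2}$, so it can be made arbitrarily small by the choice of $R$.
We make no claim about stability. We also do not decide whether all solutions of negative energy blow up in finite time, nor whether collapse at a single point occurs in $\R^3$.
\end{remark}

\subsection{Outline of the proof and further comments}\

System \eqref{Z} is invariant under $(u,n)(t)\mapsto(\bar u,n)(T-t)$. We therefore construct a solution for small $t>0$ which is singular at $t=0$. Its width is $t$, which plays the role of the small parameter in \cite{DWY}.

\smallskip
\noindent$\clubsuit$
In Sections \ref{Section3}-\ref{Section5} we use, as does \cite{DWY}, Fermi coordinates, successive corrections of the profile, and a frequency determined together with a mass constraint.
No trap is available to balance the curvature. Instead, the Schr\"odinger equation is solved for $u$ in terms of $n$ at each order, and all errors are passed to a wave equation with a nonlocal potential.
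Proposition \ref{linear} shows that this equation has no solvability condition once powers of $\log t$ are admitted. Hence the corrections can be continued to infinite order.

\smallskip
\noindent$\clubsuit$
In Section \ref{Section6} we estimate the distance to a true solution. The natural rate of the Schr\"odinger equation is $t^{-2}$, which would allow errors to grow like $e^{C/t}$. We show that, after a modulation of the phase, symmetric perturbations grow at most at the acoustic rate $t^{-1}$. This costs only a fixed power of $t$.

\smallskip
\noindent$\clubsuit$
In Section \ref{Section7} we pass to the limit along solutions which start closer and closer to the singular time.

\begin{remark}
Several tools are borrowed. The compactness argument goes back to \cite{Merle90}, and its combination with an expansion of high order is used in \cite{MRS}. A backward construction with modified energies was carried out for \eqref{Z} in \cite{KM}. Self-similar corrections with logarithms appear in \cite{KST, KS}. The use of a Mellin transform and of analytic Fredholm theory to solve such hierarchies is familiar from the theory of resonances.
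\end{remark}


\section{Some preliminaries}\label{Section3}

\subsection{The equations in Fermi coordinates}\

For a function $f$ of $z$ we have
\[
\Delta\big(fe^{i\ell\varphi}\big)=\Big(\Delta_zf+\frac{d-2}{R+z_1}\p_{z_1}f-\frac{\ell^2}{(R+z_1)^2}f\Big)e^{i\ell\varphi},
\qquad
\int_{\R^d}f\dd x=|\Sigma|\int f\,\Big(1+\frac{z_1}R\Big)^{d-2}\dd z .
\]
We put $y=z/t$ and look for solutions of the form
\[
u=t^{-1}e^{i\Theta(t)+i\ell\varphi}\,U(t,y),\qquad n=t^{-2}\mathcal N(t,y),\qquad \omega(t)=t^2\Theta'(t).
\]
Define
\[
D=t\p_t-y\cdot\nabla_y,\qquad \mathcal W=(D-2)(D-3)-\Delta_y,
\]
so that $(\p_t^2-\Delta_z)(t^{-2}\mathcal N)=t^{-4}\mathcal W\mathcal N$. Then \eqref{Z} becomes
\begin{align}
(-\Delta_y+\omega+\mathcal N)U&=it(D-1)U+\frac{(d-2)t}{R+ty_1}\p_{y_1}U-\frac{\ell^2t^2}{(R+ty_1)^2}U,\label{S}\\
\mathcal W\mathcal N-\Delta_y|U|^2&=\frac{(d-2)t}{R+ty_1}\p_{y_1}\big(\mathcal N+|U|^2\big).\label{W}
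\end{align}
We add the mass constraint
\begin{equation}\label{M}
\int_{\R^2}|U|^2J\dd y=\int_{\R^2}P^2\dd y,\qquad J=\Big(1+\frac{ty_1}R\Big)^{d-2}.
\end{equation}
By \eqref{profile}, the triple $(U,\mathcal N,\omega)=(P,N,\omega_0)$ solves \eqref{S}-\eqref{M} at order $t^0$.

\subsection{The planar operator and conventions}\

We write $\|\cdot\|$ for the $L^2$ norm and $\langle f,g\rangle=\re\int f\bar g$. Let $\mathcal S$ be the Schwartz space on $\R^2$. For an integer $j\geq0$, let $\mathcal T_j$ be the space of smooth functions on $\R^2$ such that
\[
|\p^\beta f(y)|\leq C_\beta\ly^j\quad\text{for every multi-index }\beta .
\]
If $X$ is a vector space, then $X[\log t]$ denotes the polynomials in $\log t$ with coefficients in $X$.

The operator $L=-\Delta+\omega_0+N$ on $\R^2$ has essential spectrum $[\omega_0,\infty)$. Since $P>0$ and $LP=0$, its lowest eigenvalue is $0$ and is simple. Hence, for some $c,C>0$,
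\begin{equation}\label{gap}
\langle Lg,g\rangle\geq c\|g\|_{H^1}^2-C\Big|\int gP\Big|^2,\qquad\forall\, g\in H^1(\R^2;\mathbb C).
\end{equation}
Let $\Pi$ be the orthogonal projection onto the complement of $\mathbb CP$, and let $L^{-1}$ be the inverse of $L$ on that complement. The operator $L^{-1}\Pi$ maps $H^m$ to $H^{m+2}$. It also maps $\mathcal S$ to $\mathcal S$, as one sees by iterating the identity $g=(-\Delta+\omega_0)^{-1}(Lg-Ng)$ and using the decay of $N$. We define
\begin{equation}\label{K}
\mathcal Kf=-2P\,L^{-1}\Pi(Pf).
\end{equation}
This operator maps $\mathcal T_j$ continuously to $\mathcal S$, and it maps real functions to real functions.

A scalar quantity is $O(t^\infty)$ if it is bounded by $C_Mt^M$ for every $M$. A function $F(t,x)$ is called {\em flat} if $\|\p_t^jF(t)\|_{H^m(\R^d)}=O(t^\infty)$ for all $j,m$. It is called {\em moderate} if each of these norms is bounded by a constant times some power of $t^{-1}$.
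We fix a smooth function $\chi$ with $0\leq\chi\leq1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Finally, we recall the local theory. Put $m_0=d+1$, so that $H^{m_0-2}(\R^d)$ is an algebra. Data $(u,n,n_t)$ in $H^\infty$ generate a unique local solution of \eqref{Z} in $H^\infty$. This solution continues as long as
\begin{equation}\label{criterion}
\|u\|_{H^{m_0+1}}+\|n\|_{H^{m_0}}+\|n_t\|_{H^{m_0-1}}
\end{equation}
stays bounded. See \cite{GTV, OT}; at this regularity, the formulation of \cite{OT} with $u_t$ as an additional unknown is semilinear and loses no derivatives. By uniqueness, symmetric data give symmetric solutions.


\section{Solvability of the linear problem}\label{Section4}

This section takes place in $\R^2$, and $\Delta=\Delta_y$.

\begin{proposition}\label{linear}
Let $j\geq1$ be an integer and let $F\in\mathcal T_j[\log t]$ be real. There exists a real $G\in\mathcal T_j[\log t]$ such that
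\[
(\mathcal W-\Delta\mathcal K)(t^jG)=t^jF .
\]
\end{proposition}

\begin{proof}
By linearity we may assume that $F=(\log t)^kf(y)$ with $f\in\mathcal T_j$. It suffices to find a complex solution, since we can take its real part.

\smallskip\noindent{\bf Step 1. The free operator.}
For $g\in\mathcal T_j$, let $q$ be the solution of the planar wave equation with data $(0,g)$, that is,
\[
q(s,\xi)=\frac s{2\pi}\int_{|\eta|<1}\frac{g(\xi+s\eta)}{\sqrt{1-|\eta|^2}}\dd\eta .
\]
All derivatives of $q$ are $O(\langle\xi\rangle^j)$ for $0\leq s\leq1$. For $\re\mu<2$ we set
\begin{equation}\label{R1}
\mathcal R(\mu)g\,(y)=\int_0^1\sigma^{1-\mu}\,q(1-\sigma,\sigma y)\dd\sigma .
\end{equation}
The substitution $\sigma=t/s$ gives
\[
t^{\mu-2}\,\mathcal R(\mu)g\,(z/t)=\int_t^\infty s^{\mu-3}\,q(1-t/s,\ z/s)\dd s .
\]
Applying $\p_t^2-\Delta_z$ to the right hand side, we obtain $t^{\mu-4}g(z/t)$. In other words,
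\begin{equation}\label{free}
\mathcal W\big(t^\mu\mathcal R(\mu)g\big)=t^\mu g .
\end{equation}

Taylor's formula at $\sigma=0$ reads
\[
q(1-\sigma,\sigma y)=\sum_{l<j}\sigma^lp_l(y)+e(\sigma,y),
\]
where $p_l$ is a polynomial of degree at most $l$. We claim that
\begin{equation}\label{rem}
|\p_y^\beta e(\sigma,y)|\leq C_\beta\big(\sigma\ly\big)^j,\qquad 0\leq\sigma\leq1 .
\end{equation}
Indeed, $\p_y^\beta e$ is the Taylor remainder of order $j$ of $\sigma^{|\beta|}(\p_\xi^\beta q)(1-\sigma,\sigma y)$. If $\sigma\ly\leq1$, the $j$-th derivative of this function is $O(\ly^j)$ on $[0,\sigma]$, which gives \eqref{rem}. If $\sigma\ly\geq1$, the function itself and each term of its Taylor polynomial obey the bound separately.

Consequently, the formula
\begin{equation}\label{R2}
\mathcal R(\mu)g=\sum_{l<j}\frac{p_l}{l+2-\mu}+\int_0^1\sigma^{1-\mu}e(\sigma,\cdot)\dd\sigma
\end{equation}
extends $\mathcal R(\mu)g$ to a meromorphic function on $\Omega=\{\re\mu<j+2\}$ with values in $\mathcal T_j$. Identity \eqref{free} persists by analytic continuation.

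\smallskip\noindent{\bf Step 2. Compactness.}
For $m\geq j+1$, let $Y_m$ be the Banach space with norm
\[
\|h\|_{Y_m}=\|\ly^{-j}h\|_{L^\infty}+\|\nabla^{m+1}h\| .
\]
Let now $g\in H^m$. The wave $q(s)=|\nabla|^{-1}\sin(s|\nabla|)g$ satisfies
\[
\|\p_s^lq(s)\|_{H^{m+1-l}}\leq C\|g\|_{H^m},\qquad 0\leq s\leq1,\quad 0\leq l\leq m+1 .
\]
By the Sobolev embedding, its derivatives of order at most $j$ are bounded. Since $\nabla^{m+1}p_l=0$, it follows that
\[
|e(\sigma,y)|\leq C\sigma^j\ly^j\|g\|_{H^m},\qquad \|\nabla_y^{m+1}e(\sigma,\cdot)\|\leq C\sigma^m\|g\|_{H^m}.
\]
Thus \eqref{R2} defines a meromorphic family of bounded operators $\mathcal R(\mu):H^m\to Y_m$ on $\Omega$. Its poles are simple and its residues have finite rank. From \eqref{R1}, its norm tends to $0$ as $\mu\to-\infty$ along the real axis.

By interpolation on unit balls, $\|h\|_{H^{m+1}(B(y,1))}\leq C\ly^j\|h\|_{Y_m}$. Hence $h\mapsto Ph$ is bounded from $Y_m$ to $H^{m+1}$. The operator $L^{-1}\Pi$ gains two derivatives, so \eqref{K} gives
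\begin{equation}\label{gain}
\|\ly^b\Delta\mathcal Kh\|_{H^{m+1}}\leq C_{b,m}\|h\|_{Y_m},\qquad\forall\, b\geq0 .
\end{equation}
Therefore $\mathcal A(\mu)=\Delta\mathcal K\mathcal R(\mu)$ is a meromorphic family of compact operators on $H^{j+1}$, with residues of finite rank. Moreover, $I-\mathcal A(\mu)$ is invertible for large negative $\mu$. By the meromorphic Fredholm theorem \cite[Theorem XIII.13]{RS}, the inverse $(I-\mathcal A(\mu))^{-1}$ is meromorphic on $\Omega$.

\smallskip\noindent{\bf Step 3. The logarithms.}
Choose a small circle $\mathcal C$ centered at $j$, such that $\mathcal R$ and $(I-\mathcal A)^{-1}$ have no pole on or inside $\mathcal C$, except possibly at $j$. Put
\[
g_\mu=(I-\mathcal A(\mu))^{-1}\Delta\mathcal K\mathcal R(\mu)f,\qquad G_\mu=\mathcal R(\mu)(f+g_\mu).
\]
Then
\[
g_\mu=\mathcal A(\mu)g_\mu+\Delta\mathcal K\mathcal R(\mu)f=\Delta\mathcal KG_\mu .
\]
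By \eqref{gain} and induction on $m$, the map $\mu\mapsto g_\mu$ is continuous from $\mathcal C$ to $\mathcal S$. Hence $\mu\mapsto G_\mu$ is continuous from $\mathcal C$ to $\mathcal T_j$, and \eqref{free} gives
\[
(\mathcal W-\Delta\mathcal K)(t^\mu G_\mu)=t^\mu f,\qquad\mu\in\mathcal C .
\]
We define
\[
t^jG=\frac{k!}{2\pi i}\oint_{\mathcal C}\frac{t^\mu G_\mu}{(\mu-j)^{k+1}}\dd\mu .
\]
By Cauchy's formula, $(\mathcal W-\Delta\mathcal K)(t^jG)=t^j(\log t)^kf$.
Finally, $G_\mu$ is meromorphic with values in $Y_{j+1}$, so it has at most a pole of finite order at $j$. Expanding $t^{\mu-j}$ in powers of $(\mu-j)\log t$, we see that $G$ is a polynomial in $\log t$. Its coefficients are integrals of $G_\mu$ over $\mathcal C$ against powers of $\mu-j$, and so they belong to $\mathcal T_j$.
\end{proof}


\section{The approximate solutions}\label{Section5}

\subsection{The corrections and the choice of the frequency}\

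\begin{proposition}\label{formal}
System \eqref{S}-\eqref{M} has a solution in formal series
\[
U=P+\sum_{j\geq1}t^jU_j,\qquad \mathcal N=N+\sum_{j\geq1}t^jN_j,\qquad \omega=\omega_0+\sum_{j\geq1}t^j\omega_j,
\]
with $U_j\in\mathcal S[\log t]$, real $N_j\in\mathcal T_j[\log t]$, and $\omega_j\in\R[\log t]$.
\end{proposition}

\begin{proof}
We expand $(R+ty_1)^{-1}$ in powers of $ty_1$. For the moment we allow $\omega_j$ to be complex. Suppose that the terms of order less than $j$ have been found. The equations of order $j$ are
\begin{gather}
LU_j+(\omega_j+N_j)P=A_j,\qquad 2\re\int U_jP=M_j,\label{orderj1}\\
\mathcal W(t^jN_j)-t^j\Delta\big(2P\re U_j\big)=t^jB_j .\label{orderj2}
\end{gather}
Here $A_j$, $M_j$ and $B_j$ are determined by the terms of lower order. We have $A_j\in\mathcal S[\log t]$ and $M_j\in\R[\log t]$. The real function $B_j$ is a combination of Schwartz terms and of the functions $y_1^l\p_{y_1}N_{j-1-l}$ with $0\leq l<j$, where $N_0=N$. Hence $B_j\in\mathcal T_j[\log t]$.

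For any real $N_j\in\mathcal T_j[\log t]$, equations \eqref{orderj1} are solved by
\[
\omega_j=\frac1{\|P\|^2}\int(A_j-N_jP)P,\qquad U_j=L^{-1}\Pi(A_j-N_jP)+\frac{M_j}{2\|P\|^2}P .
\]
With this choice, \eqref{orderj2} becomes
\[
(\mathcal W-\Delta\mathcal K)(t^jN_j)=t^j\Big[B_j+\Delta\Big(2PL^{-1}\Pi\re A_j+\frac{M_j}{\|P\|^2}P^2\Big)\Big].
\]
Proposition \ref{linear} provides a real solution $N_j$, and the induction is complete.

It remains to see that the mass constraint makes the frequency real. We multiply \eqref{S} by $\bar UJ$, integrate in $y$ and take the imaginary part, all in the sense of formal series. We use the identities
\[
J\Big(\Delta_y+\frac{(d-2)t}{R+ty_1}\p_{y_1}\Big)U=\dv_y(J\nabla_yU),\qquad y\cdot\nabla_yJ=t\p_tJ .
\]
They give
\[
(\im\omega)\int|U|^2J=\frac t2\int\Big[t\p_t|U|^2-\dv_y\big(y|U|^2\big)\Big]J=\frac{t^2}2\,\frac{\mathrm d}{\mathrm dt}\int|U|^2J .
\]
By \eqref{M}, the integral $\int|U|^2J$ is a nonzero constant. Hence $\im\omega=0$.
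\end{proof}

\subsection{The gluing procedure}\

We now turn the formal series into functions on $\R^d$. Fix $t_0=\min\{1/16,\ R^2/64\}$.

\begin{proposition}\label{approx}
On $(0,t_0]$ there are a real function $\Theta(t)$ and a symmetric moderate pair $(\psi,n^a)$ with the following properties. We write $u^a=e^{i\Theta}\psi$ and $\mathsf H=-\Delta+\Theta'+n^a$.

\smallskip
\noindent{\bf(1).} The wave equation $n^a_{tt}-\Delta n^a=\Delta|\psi|^2$ holds exactly, and the error
\[
\mathcal E=i\psi_t-\mathsf H\psi=e^{-i\Theta}\big(iu^a_t+\Delta u^a-n^au^a\big)
\]
is flat.

\smallskip
\noindent{\bf(2).} We have
\[
\psi=t^{-1}\chi\big(4|z|/\sqrt t\,\big)\,\tilde U(t,z/t)\,e^{i\ell\varphi},\qquad \Theta'=t^{-2}\tilde\omega(t).
\]
The function $\tilde U-P$ and all its $t\p_t$-derivatives are $O(t^{1/2})$ in every Schwartz seminorm. Likewise, $\tilde\omega-\omega_0$ and all its $t\p_t$-derivatives are $O(t^{1/2})$.

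\smallskip
\noindent{\bf(3).} The function $n^a$ is supported in $\{|z|\leq R/2\}$ and extends smoothly to $[0,t_0]\times(\R^d\setminus\Sigma)$. Moreover,
\begin{equation}\label{nbounds}
\|n^a-t^{-2}N(z/t)\|_{L^\infty}\leq Ct^{-3/2},\qquad \|n^a_t\|_{L^\infty}\leq Ct^{-3}.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1. Summation.}
Multiply the $j$-th term of each series in Proposition \ref{formal} by $\chi(t/\delta_j)$, for $j\geq1$, and call the sums $\tilde U$, $\tilde{\mathcal N}$ and $\tilde\omega$. We choose $\delta_j\downarrow0$ as in the proof of Borel's lemma.

Then, for every $k$, the function $\tilde U$ differs from its partial sum of order $k$ by $O(t^{k+1/2})$ in every Schwartz seminorm, together with all $t\p_t$-derivatives. The same holds for $\tilde\omega$.
Since $N_j\in\mathcal T_j[\log t]$, the term $t^jN_j$ and all its derivatives with respect to $t\p_t$ and $\p_y$ are $O(t^{j/2}|\log t|^{C_j})$ on $\{|y|\leq2t^{-1/2}\}$. We can therefore arrange that $\tilde{\mathcal N}$ differs from its partial sum of order $k$ by $O(t^{k/2})$ on this set, with the same derivatives.

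On this set we also have $|ty_1|\leq2\sqrt t\leq R/4$. It follows that $(\tilde U,\tilde{\mathcal N},\tilde\omega)$ solves \eqref{S} and \eqref{W} there, up to errors which are $O(t^\infty)$ with all derivatives.

Define $\psi$ and $\Theta$ as in (2), and put
\[
\tilde n=t^{-2}\chi\big(|z|/\sqrt t\,\big)\,\tilde{\mathcal N}(t,z/t).
\]
The cut-off in $\psi$ acts only where $|y|\geq t^{-1/2}/4$, and there $\tilde U$ and its derivatives are $O(t^\infty)$. Hence $i\psi_t-(-\Delta+\Theta'+\tilde n)\psi$ is flat. The error in the wave equation is
\[
F=\tilde n_{tt}-\Delta\tilde n-\Delta|\psi|^2=F_1+F_2,\qquad F_1=\chi\big(2|z|/\sqrt t\,\big)F .
\]
Here $F_1$ is flat, while $F_2$ is moderate and supported in $\{\sqrt t/2\leq|z|\leq2\sqrt t\}$.

\smallskip\noindent{\bf Step 2. The outer problem.}
Let $n_1$ and $n_2$ solve $(\p_t^2-\Delta)n_i=-F_i$ in $\R^d$. We impose zero data at $t=0$ for $n_1$, and zero data at $t=t_0$ for $n_2$. By the energy estimate, $n_1$ is flat and $n_2$ is moderate. We set
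\[
n^a=\tilde n+n_1+n_2 .
\]
Then the wave equation holds exactly. By finite speed of propagation, $n^a$ is supported in $\{|z|\leq2\sqrt{t_0}+t_0\}\subset\{|z|\leq R/2\}$.

The value $n_2(t,x)$ depends only on $F_2$ at points $(s,\tilde x)$ with $t\leq s\leq t_0$ and $|\tilde x-x|\leq s-t$. If $|z(x)|<\sqrt t/2$, then at all such points
\[
|z(\tilde x)|<\tfrac12\sqrt t+s-t\leq\tfrac12\sqrt s,
\]
because $s\leq1/16$. So $n_2$ vanishes on the support of $\psi$, and (1) follows.

If $x$ stays at a positive distance from $\Sigma$, then the same domain of dependence meets the support of $F_2$ only at times $s$ bounded away from $0$. Hence $n_2$, and with it $n^a$, is smooth up to $t=0$ away from $\Sigma$.

\smallskip\noindent{\bf Step 3. Proof of \eqref{nbounds}.}
Let $\chi_0=\chi(4|z|/R)$ and $h=n^a-\chi_0\,t^{-2}N(z/t)$. By \eqref{profile},
\[
(\p_t^2-\Delta_z)\big[t^{-2}N(z/t)\big]=\Delta_z\big[t^{-2}P^2(z/t)\big].
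\]
Therefore
\[
(\p_t^2-\Delta)h=\Delta\big[|\psi|^2-\chi_0\,t^{-2}P^2(z/t)\big]+\mathcal B\big[t^{-2}(N+P^2)(z/t)\big],
\]
where $\mathcal B=\Delta\circ\chi_0-\chi_0\Delta_z$ is an operator of first order with smooth coefficients supported in $\{|z|\leq R/2\}$.

By (2) and scaling, the right hand side is $O(t^{-5/2-k})$ in $H^k$ for every $k$. The energy estimate, started at $t_0$, gives $\|h_t\|_{H^k}\leq Ct^{-3/2-k}$.
The function $h_t$ depends only on $(t,z)$ and is supported in $\{|z|\leq R/2\}$. Agmon's inequality in $\R^2$ then yields
\[
\|h_t\|_{L^\infty}\leq C\|h_t\|^{1/2}\|h_t\|_{H^2}^{1/2}\leq Ct^{-5/2}.
\]
Integrating from $t_0$, we get $\|h\|_{L^\infty}\leq Ct^{-3/2}$. The decay of $N$ now gives \eqref{nbounds}.
\end{proof}

For later use we note that $\|\psi(t)\|^2\to|\Sigma|\,\|P\|^2$ as $t\to0$, and that
\begin{equation}\label{psibounds}
\|\psi_t\|+\|\psi\|_{L^\infty}\leq Ct^{-1},\qquad
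\|\psi_t\|_{L^\infty}+\|\nabla\psi\|_{L^\infty}\leq Ct^{-2},\qquad
|\Theta''|\leq Ct^{-3}.
\end{equation}
Also, $\langle\psi,\psi_t\rangle=\langle i\psi,\mathcal E\rangle=O(t^\infty)$, and $u^a$ is moderate.


\section{The estimates of the perturbation}\label{Section6}

\subsection{Coercivity near the sphere}\

We use the notation $[w]^2=\|\nabla w\|^2+t^{-2}\|w\|^2$.

\begin{lemma}\label{coercive}
There are $c,C>0$ such that, for all small $t$ and all $w=f(z)e^{i\ell\varphi}\in H^1(\R^d)$,
\[
\langle\mathsf Hw,w\rangle\geq c\,[w]^2-Ct^{-2}\Big|\int w\bar\psi\Big|^2 .
\]
\end{lemma}

\begin{proof}
Choose smooth functions $\chi_1,\chi_2$ of $|z|/\sqrt t$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ for $|z|\leq\sqrt t$ and $\chi_1=0$ for $|z|\geq2\sqrt t$. Then
\[
\langle\mathsf Hw,w\rangle=\sum_{i=1}^2\langle\mathsf H\chi_iw,\chi_iw\rangle+O(t)[w]^2,\qquad
\sum_{i=1}^2[\chi_iw]^2=(1+O(t))[w]^2 .
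\]
By \eqref{nbounds}, we have $\Theta'+n^a\geq\omega_0/(2t^2)$ on the support of $\chi_2$. Hence $\langle\mathsf H\chi_2w,\chi_2w\rangle\geq c\,[\chi_2w]^2$.

For the inner part, put $g(y)=t\,(\chi_1f)(ty)$. On the support of $\chi_1$ we have $(1+z_1/R)^{d-2}=1+O(\sqrt t)$. Proposition \ref{approx} gives, as $t\to0$,
\begin{gather*}
\langle\mathsf H\chi_1w,\chi_1w\rangle=|\Sigma|\,t^{-2}\big(\langle Lg,g\rangle+o(1)\|g\|^2_{H^1}\big),\qquad
[\chi_1w]^2=|\Sigma|\,t^{-2}(1+o(1))\|g\|_{H^1}^2,\\
\int w\bar\psi\dd x=|\Sigma|\int gP\dd y+o(1)\|w\| .
\end{gather*}
The lemma follows from \eqref{gap}.
\end{proof}

\subsection{The estimate in the energy space}\

For a small $\varepsilon>0$, let $(u,n)$ be the symmetric smooth solution of \eqref{Z} with
\[
(u,n,n_t)(\varepsilon)=(u^a,n^a,n^a_t)(\varepsilon).
\]
We follow it for $t\geq\varepsilon$. {\em All constants in the rest of this section, including those in $O(t^\infty)$, are independent of $\varepsilon$.} Set
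\[
W=u-u^a,\qquad \nu=n-n^a,\qquad \rho=|u|^2-|u^a|^2,\qquad v(t)=-\int_\varepsilon^t\nabla(\nu+\rho)\dd s .
\]
Since $n$ and $n^a$ both satisfy their wave equations exactly, we have
\begin{equation}\label{acoustic}
\nu_t=-\dv v,\qquad v_t=-\nabla(\nu+\rho).
\end{equation}
We define
\[
X_m=\|W\|_{H^{m+1}}+\|\nu\|_{H^m}+\|v\|_{H^m}.
\]
Let $t_*\leq t_0$ be a small constant. We work on an interval $I=[\varepsilon,t_1]\subset[\varepsilon,t_*]$ on which the solution exists and satisfies
\begin{equation}\label{boot}
X_{m_0}(t)\leq t^2 .
\end{equation}

\begin{lemma}\label{energy}
If $t_*$ is small enough, then $X_0=O(t^\infty)$ on $I$.
\end{lemma}

\begin{proof}
{\bf Step 1. Modulation of the phase.}
By \eqref{boot}, $\int u\,\overline{u^a}=\|\psi\|^2+O(t^2)$. So this integral has a smooth argument $\theta(t)=O(t^2)$, with $\theta(\varepsilon)=0$. We write
\[
u=e^{i(\Theta+\theta)}\Psi,\qquad \Psi=\psi+w .
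\]
Then $w(\varepsilon)=0$ and $\rho=|\Psi|^2-|\psi|^2$. Moreover,
\begin{equation}\label{small}
\langle w,i\psi\rangle=0,\qquad \|w\|\leq Ct^2,\qquad \|w\|_{L^\infty}\leq Ct .
\end{equation}
From $i\Psi_t=(\mathsf H+\nu+\theta')\Psi$ and $i\psi_t=\mathsf H\psi+\mathcal E$ we get
\begin{equation}\label{weq}
iw_t=\mathsf Hw+(\nu+\theta')\Psi-\mathcal E .
\end{equation}
We will estimate the quantity $X\geq0$ defined by
\[
X^2=[w]^2+\|\nu\|^2+\|v\|^2 .
\]
Differentiating the first relation in \eqref{small}, we find
\[
0=-\langle iw_t,\psi\rangle+\langle w,i\psi_t\rangle=-\langle(\nu+\theta')\Psi,\psi\rangle+\langle\mathcal E,\Psi\rangle .
\]
The product $\langle\Psi,\psi\rangle$ is bounded from below, and $|\langle\nu\Psi,\psi\rangle|\leq\|\psi\|_{L^\infty}\|\Psi\|\,\|\nu\|$. Hence
\begin{equation}\label{theta}
|\theta'|\leq Ct^{-1}X+O(t^\infty).
\end{equation}

Conservation of mass gives $\|\Psi(t)\|^2=\|\psi(\varepsilon)\|^2=\|\psi(t)\|^2+O(t^\infty)$. Thus $2\langle w,\psi\rangle=-\|w\|^2+O(t^\infty)$. Together with \eqref{small}, this yields
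\[
\Big|\int w\bar\psi\Big|\leq Ct^2\|w\|+O(t^\infty).
\]
By Lemma \ref{coercive}, for $t_*$ small,
\begin{equation}\label{Hpos}
\langle\mathsf Hw,w\rangle\geq c\,[w]^2-O(t^\infty).
\end{equation}

\smallskip\noindent{\bf Step 2. The relative energy.}
Put
\[
\mathcal F=\langle\mathsf Hw,w\rangle+\int\nu\rho+\frac12\|\nu\|^2+\frac12\|v\|^2-2\langle\mathcal E,w\rangle .
\]
By \eqref{acoustic}, $\langle\nu+\rho,\nu_t\rangle+\langle v,v_t\rangle=0$. Also $\rho_t=2\re(\bar\Psi w_t)+2\re(\bar w\psi_t)$. Therefore
\[
\mathcal F'=2\langle\mathsf Hw+\nu\Psi-\mathcal E,\ w_t\rangle+\int(\Theta''+n^a_t)|w|^2+2\langle\nu\psi_t,w\rangle-2\langle\mathcal E_t,w\rangle .
\]
We use \eqref{weq} and the identity $\langle\Psi,\Psi_t\rangle=0$ to rewrite the first term as
\[
2\langle iw_t-\theta'\Psi,\ w_t\rangle=-2\theta'\langle\Psi,w_t\rangle=2\theta'\big(\langle\psi,\psi_t\rangle+\langle w,\psi_t\rangle\big).
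\]
Now $\|w\|\leq tX$, so \eqref{psibounds} gives $|\langle w,\psi_t\rangle|\leq CX$ and $|\langle\nu\psi_t,w\rangle|\leq Ct^{-1}X^2$. With \eqref{nbounds} and \eqref{theta}, we conclude that
\begin{equation}\label{Fprime}
|\mathcal F'|\leq Ct^{-1}X^2+O(t^\infty).
\end{equation}

\smallskip\noindent{\bf Step 3. A coercive modification.}
The coupling term $\int\nu\rho$ has no sign, but it involves only a weak norm of $\nu$. Let $B=(1-t^2\Delta)^{-1/2}$. By \eqref{psibounds},
\[
\|B^{-1}(\bar\psi w)\|\leq\|\bar\psi w\|+t\|\nabla(\bar\psi w)\|\leq C[w].
\]
Since $\rho=2\re(\bar\psi w)+|w|^2$, this and \eqref{small} give
\[
\Big|\int\nu\rho\Big|\leq C\|B\nu\|\,[w]+Ct^2X^2 .
\]
In view of \eqref{Hpos}, there is a constant $K$ such that, for $t_*$ small,
\begin{equation}\label{Fpos}
\mathcal F+K\|B\nu\|^2\geq cX^2-O(t^\infty).
\end{equation}

The added term varies only at the acoustic rate. Indeed, the operators $\p_tB$ and $B\dv$ have norm at most $t^{-1}$ on $L^2$, and $\nu_t=-\dv v$. Hence
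\begin{equation}\label{Bprime}
\Big|\frac{\mathrm d}{\mathrm dt}\|B\nu\|^2\Big|\leq Ct^{-1}X^2 .
\end{equation}

\smallskip\noindent{\bf Step 4. Integration.}
The left hand side of \eqref{Fpos} vanishes at $t=\varepsilon$. From \eqref{Fprime}, \eqref{Fpos} and \eqref{Bprime} we obtain a fixed constant $C_0$ such that, for every $M$,
\[
X^2(t)\leq C_0Y(t)+C_Mt^{2M},\qquad Y(t)=\int_\varepsilon^tX^2(s)\,\frac{\mathrm ds}s .
\]
Thus $(t^{-C_0}Y)'\leq C_Mt^{2M-C_0-1}$. For $2M>C_0$ this gives $Y\leq C_Mt^{2M}/(2M-C_0)$. Therefore $X=O(t^\infty)$, and then $\theta=O(t^\infty)$ by \eqref{theta}. Finally,
\[
W=e^{i\Theta}\big[(e^{i\theta}-1)\psi+e^{i\theta}w\big],
\]
so that $X_0=O(t^\infty)$.
\end{proof}

\subsection{The estimates of higher order}\

\begin{lemma}\label{higher}
For every $m$ we have $X_m=O(t^\infty)$ on $I$.
\end{lemma}

\begin{proof}
Interpolating between Lemma \ref{energy} and \eqref{boot}, we get $X_{m_0-1}=O(t^\infty)$. We argue by induction, and assume that $m\geq m_0$ and $X_{m-1}=O(t^\infty)$.

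The function $W$ satisfies
\begin{equation}\label{Weq}
iW_t=-\Delta W+\nu u+g,\qquad g=n^aW-e^{i\Theta}\mathcal E .
\end{equation}
The space $H^{m-1}$ is an algebra. The induction hypothesis therefore gives
\[
\|g\|_{H^m}=O(t^\infty),\qquad \|u\|_{H^m}\leq Ct^{-C},\qquad \|u_t\|_{H^{m-1}}\leq Ct^{-C}(1+X_m).
\]
For $|\beta|=m$, define
\[
\mathcal F_\beta=\|\nabla\p^\beta W\|^2+2\langle\p^\beta(\nu u),\p^\beta W\rangle+\frac12\|\p^\beta\nu\|^2+\frac12\|\p^\beta v\|^2 .
\]
The second term is $O(t^\infty)X_m$. Hence
\begin{equation}\label{equiv}
X_m^2\leq C\sum_{|\beta|=m}\mathcal F_\beta+O(t^\infty).
\end{equation}

By \eqref{Weq} and \eqref{acoustic},
\[
\mathcal F_\beta'=-2\langle\p^\beta g,\p^\beta W_t\rangle+2\langle\p^\beta(\nu_tu+\nu u_t),\p^\beta W\rangle-\langle\p^\beta\rho,\p^\beta\nu_t\rangle .
\]
The terms in which all the derivatives fall on $\nu_t$ and $W$ cancel. What remains is $\mathcal F_\beta'=I_1+I_2+I_3+I_4$, where
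\begin{align*}
I_1&=-2\langle\p^\beta g,\p^\beta W_t\rangle, &
I_2&=2\langle\p^\beta(\nu_tu)-u\,\p^\beta\nu_t,\ \p^\beta W\rangle,\\
I_3&=2\langle\p^\beta(\nu u_t),\p^\beta W\rangle, &
I_4&=-\big\langle\nabla\big(\p^\beta\rho-2\re(\bar u\,\p^\beta W)\big),\ \p^\beta v\big\rangle .
\end{align*}
We estimate these terms one by one.

\smallskip
\noindent$\clubsuit$ By \eqref{Weq},
\[
I_1=2\langle\nabla\p^\beta g,\ i\nabla\p^\beta W\rangle+2\langle\p^\beta g,\ i\p^\beta(\nu u)\rangle .
\]
Since $n^a$ is real, $\langle n^a\nabla\p^\beta W,\ i\nabla\p^\beta W\rangle=0$. All other terms of $\nabla\p^\beta g$ carry at most $m$ derivatives on $W$. So $I_1=O(t^\infty)X_m$.

\smallskip
\noindent$\clubsuit$ The Leibniz rule and the product estimate in $H^{m-1}$ give
\[
|I_2|\leq C\|\nabla u\|_{H^{m-1}}\|\nu_t\|_{H^{m-1}}\|W\|_{H^m}=O(t^\infty)X_m .
\]

\noindent$\clubsuit$ After one integration by parts,
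\[
|I_3|\leq C\|\nu\|_{H^{m-1}}\|u_t\|_{H^{m-1}}\|W\|_{H^{m+1}}=O(t^\infty)(1+X_m)X_m .
\]

\noindent$\clubsuit$ We have $\rho=2\re(\overline{u^a}\,W)+|W|^2$. In $\p^\beta\rho-2\re(\bar u\,\p^\beta W)$, no factor $W$ carries more than $m-1$ derivatives. Hence
\[
|I_4|\leq C\big(t^{-C}\|W\|_{H^m}+\|\nabla W\|_{H^{m-1}}^2\big)\|v\|_{H^m}=O(t^\infty)X_m .
\]

Altogether, $|\mathcal F_\beta'|\leq O(t^\infty)(1+X_m^2)$, and $\mathcal F_\beta(\varepsilon)=0$. By \eqref{equiv} and Gronwall's lemma, $X_m=O(t^\infty)$.
\end{proof}


\section{Finishing the proofs}\label{Section7}

\begin{proof}[Proof of Theorem \ref{thm}]
By Lemma \ref{higher}, assumption \eqref{boot} implies $X_{m_0}\leq Ct^3$ on $I$. We decrease $t_*$, independently of $\varepsilon$, so that $Ct_*\leq1/2$. Recall that $X_{m_0}(\varepsilon)=0$, and that \eqref{boot} controls the norm \eqref{criterion}. A continuity argument then shows that the solution $(u_\varepsilon,n_\varepsilon)$ of Section \ref{Section6} exists on $[\varepsilon,t_*]$ and satisfies
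\[
X_m(t)\leq C_{m,M}\,t^M,\qquad\varepsilon\leq t\leq t_*,
\]
for all $m$ and $M$, uniformly in $\varepsilon$. Equations \eqref{acoustic} and \eqref{Weq} give the same bounds for all time derivatives of $W$, $\nu$ and $v$.

By the Arzel\`a-Ascoli theorem, these three functions converge in $C^\infty_{\mathrm{loc}}((0,t_*]\times\R^d)$ along a sequence $\varepsilon\to0$. By Fatou's lemma, the limits obey the same bounds. We obtain a symmetric solution
\[
(u,n)=(u^a+W,\ n^a+\nu)\in C^\infty\big((0,t_*];H^\infty\times H^\infty\big)
\]
of \eqref{Z}, in which $W$, $\nu$ and $v$ are flat and $\nu_t=-\dv v$.

The function $n^a_t(t)$ is smooth with compact support, so it belongs to $\dot H^{-1}(\R^d)$ because $d\geq3$. Hence $n_t=n^a_t-\dv v\in\dot H^{-1}$, and the energy is finite.

Since $W$ and $\nu$ are flat, the statements (1), (2) and (3), with $t$ in place of $\tau$, follow directly from parts (2) and (3) of Proposition \ref{approx}. To conclude, we perform this construction with $-\ell$ in place of $\ell$, set $T=t_*$, and pass to the solution $(\bar u,n)(T-t)$.
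\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
System \eqref{VZ} is invariant under rigid motions. So we may assume that the circle is $\{|x'|=\alpha R,\ x_3=0\}$ for some $R>0$. Let $(u,n)$ be the solution of Theorem \ref{thm} with $d=3$ and $\ell=1$. Write $u=f(t,z)e^{i\varphi}$ and put
\[
E=f\,(-\sin\varphi,\ \cos\varphi,\ 0).
\]
The function $fe^{-i\varphi}$ is the reflection of $u$ in $x_2$, so it also solves $iu_t+\Delta u=nu$. The components of $E$ are linear combinations of $fe^{i\varphi}$ and $fe^{-i\varphi}$. Hence $E\in C^\infty([0,T);H^\infty)$ and $iE_t+\Delta E=nE$. Moreover,
\[
|E|^2=|u|^2,\qquad \|\nabla E\|=\|\nabla u\|,\qquad \dv E=0 .
\]
The last identity gives $\Delta E=-\nabla\times(\nabla\times E)$. Therefore the pair
\[
\Big(\alpha^{-1/2}E(t/\alpha,\ x/\alpha),\ \ \alpha^{-1}n(t/\alpha,\ x/\alpha)\Big)
\]
solves \eqref{VZ}. It blows up at time $\alpha T$, on the given circle and at the stated rate.
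\end{proof}


\end{document}
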